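\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\e}{\varepsilon}
\newcommand{\ft}{\mathfrak t}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Spatial averages for the nonlinear heat equation]{Spatial averages for the nonlinear stochastic heat equation driven by rough noise colored in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic heat equation on the real line with smooth bounded nonlinear coefficients, driven by a fractional noise that is rough in space and correlated in time. The equation is understood as a limit of renormalized smooth approximations. We prove that it has a global solution and that its spatial averages satisfy a functional central limit theorem, with rate $R^{-1/2}$ in Wasserstein distance at each time. We also show that the limit is nondegenerate under a mild condition. The solution is built by a comparison argument that works on $\R^d$ in the whole subcritical regime. The normal approximation needs neither an explicit chaos expansion nor Malliavin differentiability.
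\end{abstract}
\maketitle

\section{Introduction}

We consider the equation on $\R_+\times\R$
\begin{equation}\label{SHE}
\frac{\partial u}{\partial t}=\frac12\Delta u+b(u)+\sigma(u)\dot W,\qquad u(0,\cdot)\equiv1,
\end{equation}
where $b,\sigma\in C_b^\infty(\R)$ are bounded together with all their derivatives. The noise $\dot W$ is centered Gaussian on $\R^2$, with
\begin{equation}\label{cov}
\E[W(f)^2]=\int_{\R^2}|\hat f(\omega,k)|^2\,|\omega|^{1-2H_0}|k|^{1-2H_1}\,d\omega\,dk .
\end{equation}
The Hurst parameters are $H_0\in(0,1)$ in time and $H_1\in(0,1/2]$ in space. We work under either of the following hypotheses.

\smallskip
{\bf (H1)} $2\min(H_0,1/2)+H_1>5/4$.

{\bf (H2)} $2H_0+H_1>5/3$.
\smallskip

The first contains all $H_0\ge1/2$, $H_1>1/4$, and also noises that are rough in time. The second allows $H_1$ to be arbitrarily small. We fix an irrational $\alpha$ with $1/4<\alpha<2\min(H_0,1/2)+H_1-1$ under {\bf (H1)}, or with $2/3<\alpha<\min(1,2H_0+H_1-1)$ under {\bf (H2)}.

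In general the product $\sigma(u)\dot W$ has to be renormalized. Let $\dot W_\e$ be the convolution of $\dot W$ with the parabolic rescaling of a smooth mollifier, even in $x$ and supported in the unit ball. For a rooted tree $\ft$ with $|\ft|$ vertices put $\sigma_\ft=\prod_{v\in\ft}\sigma^{(n(v))}$, where $n(v)$ is the number of children of $v$. The tree with two vertices gives $\sigma'\sigma$. The approximating equation is
\begin{equation}\label{app}
\frac{\partial u_\e}{\partial t}=\frac12\Delta u_\e+b(u_\e)+\sigma(u_\e)\dot W_\e-\sum_{2\le|\ft|<2/\alpha}c^\e_\ft\,\sigma_\ft(u_\e),\qquad u_\e(0,\cdot)\equiv1,
\end{equation}
with the deterministic BPHZ constants $c_\ft^\e$ recalled in Section \ref{models}. Adding fixed numbers to these constants amounts to changing $b$. Our main result concerns the limit $u$ of $u_\e$ and its spatial averages
\[
A_t(R)=\int_{-R}^R\big(u(t,x)-\E[u(t,x)]\big)\,dx .
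\]

\begin{theorem}\label{main}
Assume {\bf (H1)} or {\bf (H2)}.
\begin{itemize}
\item[(i)] As $\e\to0$, $u_\e$ converges, locally uniformly on $\R_+\times\R$ and in every $L^p(\Omega)$, to a continuous field $u$. This field is stationary in space and does not depend on the mollifier.
\item[(ii)] The integral $\Sigma(s,t)=\int_\R\Cov(u(s,x),u(t,0))\,dx$ converges absolutely. As $R\to\infty$, the process $\{R^{-1/2}A_t(R):t\ge0\}$ converges in law in $C(\R_+;\R)$ to a centered Gaussian process with covariance $2\Sigma$.
\item[(iii)] If $\Sigma(t,t)>0$, then for all large $R$ the Wasserstein distance satisfies
\[
d_W\Big(A_t(R)\big/\sqrt{\Var A_t(R)},\ N(0,1)\Big)\le C_tR^{-1/2}.
\]
\item[(iv)] Suppose that $\sigma(1)\ne0$, that $\sigma$ is constant on no open interval, and that $b$ vanishes at the zeros of $\sigma$. Then $\Sigma(t,t)>0$ for every $t>0$.
\end{itemize}
\end{theorem}

Some condition is needed in (iv). If $H_1<1/2$, $b=0$ and $\sigma\equiv1$, the variance of $A_t(R)$ has order $R^{2H_1}$ only.

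Huang, Nualart and Viitasaari \cite{HNV} proved the first central limit theorem (CLT) of this kind, for space-time white noise and Lipschitz $\sigma$. Spatially colored noise was treated in \cite{HNVZ}. Both papers use It\^o calculus, so the noise is white in time. For noise colored in time, Nualart and Zheng \cite{NZ} treated $\sigma(u)=u$ in the Skorohod sense. Nualart, Song and Zheng \cite{NSZ}, whose paper is our starting point, did the same for rough noise, and Nualart, Xia and Zheng \cite{NXZ} obtained the rate $R^{-1/2}$ in total variation. These three works depend on the explicit chaos expansion of the linear equation, and \cite{NXZ} notes that for other coefficients even existence is unclear. As far as we know, no CLT was available for a nonlinear $\sigma$ when the noise is colored in time, or when it is rough in space. For rough noise that is white in time, the It\^o equation was solved in \cite{HHLNT,HW},  but the uniqueness results there need spatial decay of the data or of the nonlinearity.

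The theory of regularity structures \cite{Ha,HP,BHZ,BCCH,HS} solves equations such as \eqref{SHE} on a torus, up to a possible explosion time. For linear $\sigma$, Hairer and Labb\'e \cite{HL} obtained global solutions on the whole space. Outside the It\^o setting, the global results known to us for nonlinear $\sigma$ \cite{CFG,CFW,SZZ} concern noises of regularity close to $-1$, where one counterterm suffices. Under {\bf (H1)} the regularity goes down to $-7/4$.

The proof of Theorem \ref{main} has two main steps. The first constructs the solution and shows that it depends very little on distant noise. It holds in every dimension and for every subcritical regularity $\alpha-2$. Its only assumption, {\bf (M)}, is that the BPHZ models converge. We verify this under {\bf (H1)} and {\bf (H2)} in Section \ref{models}.

\begin{theorem}\label{global}
Let $d\ge1$, let $\alpha\in(0,1)$ be irrational, and let $\dot W$ be a noise on $\R^{1+d}$ satisfying {\bf (M)}. Then \eqref{app} has a unique continuous mild solution on $\R_+\times\R^d$, and the conclusion of Theorem \ref{main}{\rm(i)} holds. Moreover, for $r=1,2,4,\dots$ there is a field $u^r$, depending only on the noise in $\{|x|\le r+2\}$, such that for all $T,p,N\ge1$ and $s,t\le T$,
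\begin{equation}\label{loc}
\Big\|\sup_{t\le T,\,|x|\le r/2}|u-u^r|(t,x)\Big\|_p\le Cr^{-N},\qquad
\|u^r(t,0)-u^r(s,0)\|_p\le Cr^d|t-s|^{\alpha/8}.
\end{equation}
\end{theorem}

The comparison principle was used in \cite{CFG} when zeros of $\sigma$ confine the solution. We compare instead with solutions restarted from constants, whose short-time behavior is uniform in the constant. The same short-time estimates provide barriers that give \eqref{loc}.

The second step shows that such a localization alone implies a quantitative CLT, although the noise has correlations of infinite range. For a functional $F$ of the noise, $F_x$ denotes its spatial translate by $x$.

\begin{theorem}\label{BE}
Let $\dot W$ satisfy \eqref{cov} with any $H_0\in(0,1)$ and $H_1\in(0,1/2]$. Let $F=\sum_{\ell=1,2,4,\dots}F^\ell$, where $F^\ell$ is centered and depends only on the noise in $\R\times[-\ell,\ell]$, and suppose $\sum_\ell\ell^2\|F^\ell\|_4<\infty$. Then $x\mapsto\E[F_xF]$ is integrable. If its integral is positive, then $S_R=\int_{-R}^RF_x\,dx$ satisfies, for large $R$,
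\[
d_W\big(S_R/\sqrt{\Var S_R},\ N(0,1)\big)\le CR^{-1/2}.
\]
\end{theorem}

The proof combines a decomposition of the noise into scales with Stein's method for local dependence \cite{BKR,CGS}; see \cite{Fi} for another multiscale version of that method. Gebelein's inequality, which underlies Lemma \ref{geb}, was used for rates of convergence in \cite{NPY}, for Malliavin differentiable functionals. Localization of It\^o equations goes back to \cite{CJK}. Li and Milesis \cite{LM} recently combined it with Stein's method for white noise.

\begin{remark}
Theorem \ref{main} complements \cite{NSZ,NXZ} and does not contain them. Our coefficients are bounded, the solution is the renormalized one and not the Skorohod one, and the rate is in Wasserstein distance. We do not cover the part of the range of \cite{NSZ} where $H_1\le1/4$ and $2H_0+H_1\le5/3$. Only {\bf (M)} is missing there, since {\bf (H1)} and {\bf (H2)} are used nowhere else.
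\end{remark}

Section \ref{prelim} collects the tools. Section \ref{seccov} treats the limiting covariance and proves part (iv). Section \ref{secfdd} proves Theorem \ref{BE} and part (iii), and Section \ref{sectight} completes part (ii). Section \ref{secglobal}, which does not use Sections \ref{seccov}--\ref{sectight}, proves Theorem \ref{global}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
The letters $\ell,m,n,r$ range over $\LL=\{1,2,4,\dots\}$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\|\cdot\|_\infty$ for the supremum in space, $P_t=e^{t\Delta/2}$, and $B_r=\{|x|\le r\}$. The constant $C$ may change from line to line.

\subsection{Decomposition of the noise}
Suppose $H_1<1/2$ and put $\psi_a=\1_{[0,a]}-\1_{[-a,0]}$. Since $|\hat\psi_a(k)|^2=16k^{-2}\sin^4(ak/2)$, we have
\[
|k|^{1-2H_1}=c\int_0^\infty|\hat\psi_a(k)|^2a^{2H_1-4}\,da .
\]
Let $\varphi_1(k)$ be the contribution of $a\le1$, and $\varphi_m(k)$, $m\ge2$, that of $m/2<a\le m$. We realize $W$ as a sum $\sum_mW^{(m)}$ of independent noises with spectral densities $|\omega|^{1-2H_0}\varphi_m(k)$, and we set $\vartheta=1-H_1$. If $H_1=1/2$, we take $W^{(1)}=W$, $W^{(m)}=0$ for $m\ge2$, and $\vartheta=1$. In both cases
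\[
\vartheta>1/2,\qquad \varphi_1(k)>0\ \text{ for }k\neq0,
\]
and the covariance of $W^{(m)}$ vanishes at spatial distances larger than $2m$.

Put $W^{>m}=\sum_{n>m}W^{(n)}$, and let $\C_m$ be the $\sigma$-field generated by the $W^{(n)}$ with $n>m$. Let $\A_\ell(x)$ be generated by the restrictions of $W^{(1)},\dots,W^{(\ell)}$ and $W^{>\ell}$ to $\R\times[x-\ell,x+\ell]$, and put $\A_\ell=\A_\ell(0)$. Then $\A_{\ell'}(y)\subset\A_\ell(x)$ when $|x-y|+\ell'\le\ell$. Given $\C_m$, the only randomness left in $\A_\ell(x)$ is that of $W^{(1)},\dots,W^{(m)}$ over $[x-\ell,x+\ell]$. This gives the following property.

\smallskip
{\bf (I)} Several groups of $\sigma$-fields $\A_\ell(x)$ are conditionally independent given $\C_m$ if intervals $[x-\ell,x+\ell]$ from different groups are at distance at least $2m$.

\subsection{Renormalized models}\label{models}
Here the dimension is $d\ge1$. Write the heat kernel as a smooth remainder plus a compactly supported kernel $\mathsf K$, non-anticipative and even in $x$, as in \cite[Section 5]{Ha}. The regularity structure \cite{BHZ} of \eqref{SHE} is spanned by trees built from polynomials, a noise $\Xi$ of degree $\alpha-2$, and edges $\mathcal I$ and $\mathcal I'$ of degrees $2$ and $1$, which represent $\mathsf K$ and $\nabla\mathsf K$. Each vertex carries any number of edges $\mathcal I$ and at most one factor $\Xi$ or $\mathcal I'$. Every tree other than $\Xi$ has degree at least $2\alpha-2$.

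Let $Z^\e$ be the BPHZ model of $\dot W_\e$, truncated at a generic degree $\gamma\in(2-\alpha,2)$. It is stationary, and on a compact set it is a function of the noise in a bounded neighborhood of that set. Our hypothesis is the following.

\smallskip
{\bf (M)} The noise is centered, stationary, Gaussian, and invariant in law under $x\mapsto-x$. On every compact set and in every $L^p(\Omega)$, the models $Z^\e$, $\e\le1$, are bounded and converge as $\e\to0$, to a limit that does not depend on the mollifier.
\smallskip

We use three published results. In the last two, $\chi=\chi_r$ is a smooth cutoff, equal to $1$ on $B_r$ and supported in $B_{r+1}$, with derivatives bounded uniformly in $r$.

\smallskip
{\bf (R1)} \emph{Convergence of models} \cite{HS}. Suppose a stationary Gaussian noise has spectral density at most $C(1+|\omega|^{1/2}+|k|)^{-2s}$, so that it satisfies the spectral gap inequality for the parabolic Sobolev space $H^s$. If $\alpha-2<s-\frac{d+2}2$ and $2\alpha-2>-\frac{d+2}2$, then the models converge as in {\bf (M)}.

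\smallskip
{\bf (R2)} \emph{Short-time estimates} (\cite[Propositions 6.12, 6.13, Theorem 7.1, Lemma 7.3]{Ha} and \cite[Section 3]{HP}). For $0<t-s\le1$, let $\mathcal D$ be the space $\mathcal D^{\gamma,0}$ of function-like modelled distributions on $(s,t]\times\R^d$, with global suprema. Its norm dominates $\sup|\langle V,\1\rangle|$, and the lift of $P_{\cdot-s}f$ has norm at most $C\|f\|_\infty$. With $\mathcal P$ the abstract heat convolution, put
\[
\mathcal N(V)=\mathcal P\,\1_{(s,\infty)}\,\chi\,\big(F(V)\Xi+B(V)\big),\qquad\kappa=\alpha/4 .
\]
There is an integer $q\ge1$ such that, for $V$ and the admissible model $Z$ in bounded sets, $\mathcal N(V)$ is bounded in $\mathcal D$ and is Lipschitz in $(V,Z)$, both with constant
\[
C\big(\|F\|_{C^q}+\|B\|_{C^q}\big)(t-s)^\kappa .
\]
These estimates are local. They involve $Z$ only through the maximum of its norms on boxes of fixed size near the support of $\chi$, and $C$ does not depend on $r$. The smooth remainder of the heat kernel is summed over unit cubes using its Gaussian decay.

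\smallskip
{\bf (R3)} \emph{The renormalized equation} \cite{BCCH}. If $V=P_{\cdot-s}f+\mathcal N(V)$ with $Z=Z^\e$, $F=\sigma$ and $B=b$, then $v=\langle V,\1\rangle$ is a mild solution of
\begin{equation}\label{cut}
\partial_tv=\tfrac12\Delta v+\chi b(v)+\chi\sigma(v)\dot W_\e-\sum_{2\le|\ft|<2/\alpha}c_\ft^\e\,\chi^{|\ft|}\sigma_\ft(v),\qquad v(s)=f .
\end{equation}
In \cite{BCCH} the counterterm is a sum over trees of negative degree. Each term is a BPHZ constant times an elementary differential, divided by a symmetry factor. That identity is pointwise, and $\chi$ is included by treating $x$ as a further unknown. Here a contributing tree has a noise at every vertex and degree $|\ft|\alpha-2+j<0$, where $j$ is its polynomial degree. So $j\le1$, and the constants with $j=1$ vanish by the symmetry $x\mapsto-x$. This gives \eqref{cut} and defines the $c_\ft^\e$, which do not depend on $b$, $\sigma$ or $\chi$.

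\begin{lemma}
Each of {\bf (H1)} and {\bf (H2)} implies {\bf (M)}.
\end{lemma}

\begin{proof}
Assume {\bf (H1)}. If $H_0\le1/2$, apply {\bf (R1)} with $s=2H_0+H_1-3/2$. If $H_0>1/2$, the time covariance is $c|t|^{2H_0-2}$. Keep it on a large interval $[-L,L]$, continue it by its tangents until they reach zero, and set it to zero afterwards. By P\'olya's criterion the result has a nonnegative bounded Fourier transform. So {\bf (R1)} applies to the modified noise, with $s=H_1-1/2$. The two noises have the same law on time windows of length $L$, and $L$ is arbitrary.

Under {\bf (H2)} the result is essentially due to Deya \cite{De}, and we give the computation. The trees of negative degree are $\Xi$, $X\Xi$, $\mathcal I'\Xi$ and $\Xi\mathcal I\Xi$. Test them against a smooth function $\phi$ at parabolic scale $1/L\le1$. By \cite[Theorem 10.7]{Ha}, it suffices to show, for some $\eta>0$, that each has second moment $O(L^{-2\deg-\eta})$, and that its difference from the limit obeys the same bound with a factor $\e^\eta$.

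Fix $\beta$ with $\alpha<\beta<\min(1,2H_0+H_1-1)$. Write $p=(\omega,k)$ and $|p|=|\omega|^{1/2}+|k|$, and let $\mu$ be the spectral measure. We have $|\hat{\mathsf K}(p)|\le C(1+|p|)^{-2}$. Since $H_0>1/2$, the ball of radius $L$ around $p$ has $\mu$-measure at most $CL^{4-2\beta}(1+|p|/L)^{1-2H_1}$. So the variance is $O(L^{4-2\beta})$ for $\Xi$, and $O(L^{2-2\beta})$ for $X\Xi$ and $\mathcal I'\Xi$. The last tree is represented at the origin by
\[
\dot W_\e\,\big(\mathsf K*\dot W_\e-\mathsf K*\dot W_\e(0)\big)-\E[\dot W_\e\,\mathsf K*\dot W_\e].
\]
Its mean is bounded by $C\int|\hat{\mathsf K}\hat\phi|\,d\mu\le CL^{2-2\beta}$. Since $1<2\beta<2$, its variance is at most
\[
C\iint|\hat{\mathsf K}(p)|^2|\hat\phi(p+p')-\hat\phi(p')|^2\mu(dp')\mu(dp)
\le CL^{4-2\beta}\sum_{n\in\LL}n^{-2\beta}\min\Big(\frac{n^2}{L^2},\frac nL\Big)\le CL^{4-4\beta}.
\]
For the differences, the integrands gain a factor $C\e^\eta(1+|p|)^\eta(1+|p'|)^\eta$. For small $\eta$ this only lowers $\beta$ slightly.
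\end{proof}

\section{Limiting covariance structure}\label{seccov}

We first show that a local functional hardly sees the large scales of the noise.

\begin{lemma}\label{geb}
Let $p\ge2$ and $j\in\{1,2\}$. Suppose $F\in L^p(\A_\ell)$ has no Wiener chaos components of order less than $j$. For $m\ge\ell$, $\E[F|\C_m]$ is a function of the restriction of $W^{>m}$ to $\R\times[-\ell,\ell]$, and
\[
\|\E[F|\C_m]\|_p\le C_p(\ell/m)^{j\vartheta}\|F\|_p .
\]
\end{lemma}

\begin{proof}
We may assume $H_1<1/2$. Let $f$ be a function on $\R$ supported in $[-\ell,\ell]$, with integral $J$. Its primitive is $J\1_{(0,\infty)}+g$, with $g$ supported in $[-\ell,\ell]$, and
\[
f*\psi_a=J\psi_a+\big(2g-g(\cdot-a)-g(\cdot+a)\big).
\]
Let $a\ge4\ell$. The last term has squared $L^2$ norm $6\|g\|_{L^2}^2$. It vanishes on $\{\ell<|y|<a-\ell\}$, a set of length at least $a$. Hence $\|f*\psi_a\|_{L^2}^2\asymp aJ^2+\|g\|_{L^2}^2$, and for $m\ge4\ell$,
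\[
\int_m^\infty\|f*\psi_a\|_{L^2}^2\,a^{2H_1-4}da\asymp m^{-2\vartheta}J^2+m^{-2\vartheta-1}\|g\|_{L^2}^2 .
\]
Now let $f$ be a test function supported in $\R\times[-\ell,\ell]$. Applying this at each time frequency gives
\[
\|W^{>m}(f)\|_2\le\rho\,\|W^{>\ell}(f)\|_2,\qquad\rho=C(\ell/m)^\vartheta .
\]
The inequality is trivial for $\ell\le m<4\ell$.

The variables $\sum_{n\le\ell}W^{(n)}(f_n)+W^{>\ell}(f)$ are dense in the Gaussian space of $\A_\ell$, and their conditional expectation given $\C_m$ is $W^{>m}(f)$. So this projection has norm at most $\rho$. On the $i$th chaos, conditional expectation acts by the $i$th tensor power of the projection. This proves the measurability claim. By hypercontractivity \cite[Corollary 2.8.14]{NP},
\[
\|\E[F|\C_m]\|_p\le\sum_{i\ge j}\big(\rho\sqrt{p-1}\big)^i\|F\|_2 .
\]
This gives the result if $\rho\sqrt{p-1}\le1/2$. Otherwise the bound $\|F\|_p$ suffices.
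\end{proof}

For a centered $\A_\ell(x)$-measurable $F$, set $D_\ell F=F-\E[F|\C_\ell]$, and $D_mF=\E[F|\C_{m/2}]-\E[F|\C_m]$ for $m>\ell$. Then $D_mF$ is $\A_m(x)$-measurable and, with $j$ as in the lemma,
\begin{equation}\label{Dm}
F=\sum_{m\ge\ell}D_mF,\qquad\E[D_mF|\C_m]=0,\qquad\|D_mF\|_p\le C(\ell/m)^{j\vartheta}\|F\|_p .
\end{equation}

\begin{lemma}\label{mom}
{\rm(a)} If $F,F'\in L^2(\A_\ell)$ are centered, then
\[
|\E[F_xF']|\le C(1+|x|/\ell)^{-2\vartheta}\|F\|_2\|F'\|_2 .
\]
{\rm(b)} Let $I$ be a bounded interval and let $G(x)$, $x\in I$, be a measurable family, with $G(x)$ centered and $\A_\ell(x)$-measurable. Then for $p\ge2$,
\[
\Big\|\int_IG(x)\,dx\Big\|_p\le C_p\sqrt{\ell|I|}\,\sup_x\|G(x)\|_p .
\]
\end{lemma}

\begin{proof}
(a) We may assume $4m\le|x|<8m$ with $m\ge\ell$. By {\bf (I)}, $\E[F_xF']=\E\big[\E[F_x|\C_m]\,\E[F'|\C_m]\big]$. Apply Lemma \ref{geb} to both factors.

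(b) Fix $m\ge\ell$ and cut $I$ into consecutive blocks of length $4m$, the last possibly shorter. By {\bf (I)} and \eqref{Dm}, the integrals of $D_mG(x)$ over the even blocks are conditionally independent and centered given $\C_m$. The same holds for the odd blocks. Burkholder's inequality gives
\[
\Big\|\int_ID_mG(x)\,dx\Big\|_p\le C\sqrt{m|I|}\,(\ell/m)^\vartheta\sup_x\|G(x)\|_p .
\]
Sum over $m$, using $\vartheta>1/2$.
\end{proof}

Call $F$ \emph{quasi-local} if $F=\sum_\ell F^\ell$, with $F^\ell$ centered and $\A_\ell$-measurable, and $\sum_\ell\ell^2\|F^\ell\|_2<\infty$. For two such variables, Lemma \ref{mom}(a) shows that $\E[F_xF']$ is integrable in $x$. By dominated convergence,
\begin{equation}\label{lim}
\lim_{R\to\infty}\frac1{2R}\,\E\Big[\int_{-R}^RF_x\,dx\int_{-R}^RF'_x\,dx\Big]=\int_\R\E[F_xF']\,dx .
\end{equation}
In particular, the right-hand side is a positive semidefinite bilinear form.

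With the convention $u^{1/2}=0$, we have
\begin{equation}\label{tel}
u(t,0)=\sum_r\big(u^r(t,0)-u^{r/2}(t,0)\big),
\end{equation}
and the $r$th term depends only on the noise in $\R\times[-4r,4r]$. By \eqref{loc}, the centered variable $u(t,0)-\E[u(t,0)]$ satisfies the assumptions of Theorem \ref{BE} and is quasi-local. The same holds for $\sigma(u(t,0))$ after centering. So $\Sigma$ is well defined, and $R^{-1}\Cov(A_s(R),A_t(R))\to2\Sigma(s,t)$.

To show that $\Sigma(t,t)>0$, we perturb the noise just before time $t$. Fix $a\in C_c^\infty((0,1))$ with integral $1$, and fix $\phi\in C_c^\infty(\R)$. For small $\tau$ put
\begin{equation}\label{h}
h(s,x)=\tau\,a\big((t-s)/\tau\big)\,\phi(x).
\end{equation}
This is a Cameron--Martin shift of $\dot W$, with squared norm $C\tau^{4-2H_0}$. We write $X^h$ for a functional $X$ evaluated at the shifted noise. The next result is proved at the end of Section \ref{secglobal}.

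\begin{proposition}\label{resp}
Let $t>0$.
\begin{itemize}
\item[(a)] As $\tau\to0$, $\displaystyle\int_\R\E\big|u^h(t,x)-u(t,x)-\tau^2\phi(x)\sigma(u(t,x))\big|\,dx=o(\tau^2)$.
\item[(b)] If $z\ne1$ and $\sigma(z)=b(z)=0$, then $u(t,0)$ is not almost surely equal to $z$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Suppose $\Sigma(t,t)=0$. By the Cauchy--Schwarz inequality for \eqref{lim},
\begin{equation}\label{null}
\int_\R\E[u(t,x)Y]\,dx=0\qquad\text{for every $\ell$ and every centered }Y\in L^2(\A_\ell).
\end{equation}
Take a nonzero $f\in C_c^\infty(\R)$ and define $\phi$ by $\hat\phi=\varphi_1\hat f$. Since $W^{(1)}$ has finite range, $\phi\in C_c^\infty(\R)$. Then \eqref{h} is the covariance of $\dot W^{(1)}$ with a variable $G=W^{(1)}(\tilde a\otimes f)$. Indeed, the Fourier transform of $\tilde a$ is a multiple of $|\omega|^{2H_0-1}$ times that of the time factor in \eqref{h}. We therefore realize $h$ as a shift of $W^{(1)}$. Its density $\mathcal E=\exp(G-\frac12\E G^2)$ is $\A_\ell$-measurable for large $\ell$.

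Let $B$ be bounded and $\A_\ell$-measurable, and take $Y=B^{-h}\mathcal E-B$ in \eqref{null}. By the Cameron--Martin theorem, $Y$ is centered and
\[
\int_\R\E\big[(u^h(t,x)-u(t,x))B\big]\,dx=0 .
\]
Divide by $\tau^2$ and use Proposition \ref{resp}(a). As $B$ and $\ell$ are arbitrary, $\int\phi(x)\sigma(u(t,x))\,dx=0$ almost surely.

The field $\sigma(u(t,\cdot))$ has an integrable covariance, hence a spectral density $\nu$, and we have just shown that $\int|\hat\phi|^2\nu=0$. Since $\hat\phi\ne0$ almost everywhere, $\nu=0$, so $\sigma(u(t,\cdot))$ is constant. As $u(t,\cdot)$ is continuous and $\sigma$ is constant on no interval, $u(t,\cdot)$ is constant in $x$. Its covariance is integrable, so it equals a deterministic number $z$. Then $u^h(t,\cdot)=z$ too, and Proposition \ref{resp}(a) gives $\sigma(z)=0$. Hence $b(z)=0$ and $z\ne1$. This contradicts Proposition \ref{resp}(b).
\end{proof}

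\section{Convergence of finite-dimensional distributions}\label{secfdd}

\begin{proof}[Proof of Theorem \ref{BE}]
Integrability of the covariance was shown in Section \ref{seccov}. Let $\Sigma>0$ be its integral, and put $I=[-R,R]$ and $\lambda=(2R)^{-1/2}$.

\smallskip
{\bf Step 1: Removing the first chaos.} If $H_1<1/2$, let $L^\ell$ be the first chaos component of $F^\ell$. If $H_1=1/2$, let $L^\ell=0$. Put $X^\ell=F^\ell-L^\ell$. Both variables are $\A_\ell$-measurable, with $L^4$ norms at most $C\|F^\ell\|_4$. Set
\[
S=\lambda\sum_\ell\int_IX^\ell_x\,dx,\qquad L=\lambda\sum_\ell\int_IL^\ell_x\,dx,\qquad\varsigma^2=\Var S .
\]
Then $\lambda S_R=S+L$, the variable $L$ is Gaussian, and $\E[SL]=0$.

For a test function $f$, \eqref{cov} gives $\Var\int_IW(f)_x\,dx=O(R^{2H_1})$. By density and Lemma \ref{mom}(b), $\Var L\to0$. Thus $\varsigma^2\to\Sigma$, and we may assume that $\varsigma$ is bounded below.

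Put $Y^{\ell,m}=D_mX^\ell$ for $m\ge\ell$. If $H_1<1/2$, then \eqref{Dm} applies with $j=2$. If $H_1=1/2$, then $Y^{\ell,m}=0$ for $m>\ell$. Since $2\vartheta>1$, in both cases
\begin{equation}\label{sumY}
\sum_\ell\sum_{m\ge\ell}m\,\|Y^{\ell,m}\|_4\le C\sum_\ell\ell\,\|F^\ell\|_4<\infty .
\end{equation}

\smallskip
{\bf Step 2: Stein's equation.} Discarding $L$ could cost $R^{H_1-1/2}$, so we keep it as a parameter. Let $f$ be smooth and $1$-Lipschitz, and let $N$ be an independent standard normal variable. The function
\[
g(y,z)=-\int_0^1\E f'\big(\theta y+\sqrt{1-\theta^2}\,\varsigma N+z\big)\,d\theta
\]
is the bounded solution of
\[
\varsigma^2\partial_yg-yg=f(y+z)-\E f(\varsigma N+z).
\]
Gaussian integration by parts gives $|\nabla g|\le C/\varsigma$, and $|\partial_y^2g|\le2/\varsigma^2$ by \cite[Lemma 2.4]{CGS}. The other second derivatives have a factor $\theta$ or $1$ under the integral in place of $\theta^2$. Since $|\E f'''(\cdots)|\le C\varsigma^{-2}(1-\theta^2)^{-1}$, they differ from $\partial_y^2g$ by at most $C/\varsigma^2$. So the first and second derivatives of $g$ are bounded, uniformly in $f$ and $R$.

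The variable $\varsigma N+L$ is Gaussian with the same variance as $S+L$. It therefore suffices to prove
\begin{equation}\label{stein}
\big|\E\big[Sg(S,L)-\varsigma^2\partial_yg(S,L)\big]\big|\le C\lambda .
\end{equation}

\smallskip
{\bf Step 3: Proof of \eqref{stein}.} For $x\in I$ define the $\R^2$-valued variables
\[
T^{m,n}(x)=\int_{I\cap\{|y-x|\le3m+n\}}(X^n_y,L^n_y)\,dy,\qquad T^m(x)=\sum_nT^{m,n}(x).
\]
By Lemma \ref{mom}(b),
\begin{equation}\label{T}
\|T^{m,n}(x)\|_4\le C\sqrt m\,n\,\|F^n\|_4,\qquad\|T^m(x)\|_4\le C\sqrt m .
\end{equation}
By {\bf (I)}, the vector $(S,L)-\lambda T^m(x)$ is conditionally independent of $Y_x^{\ell,m}$ given $\C_m$. By \eqref{Dm}, $Y_x^{\ell,m}$ is then orthogonal to every square integrable function of this vector. Taylor's formula at $(S,L)$ yields
\[
\E\big[Y_x^{\ell,m}g(S,L)\big]=\lambda\,\E\big[Y_x^{\ell,m}\,T^m(x)\cdot\nabla g(S,L)\big]+O\big(\lambda^2m\|Y^{\ell,m}\|_2\big).
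\]
Multiply by $\lambda$, integrate over $I$, and sum over $\ell\le m$. By \eqref{sumY},
\[
\E[Sg(S,L)]=\E[\Gamma\cdot\nabla g(S,L)]+O(\lambda),\qquad
\Gamma=\lambda^2\sum_{\ell\le m}\int_IY_x^{\ell,m}\,T^m(x)\,dx .
\]
The same orthogonality gives $\E\Gamma=(\E[S^2],\E[SL])=(\varsigma^2,0)$.

Finally, $Y_x^{\ell,m}T^{m,n}(x)$ is $\A_{8mn}(x)$-measurable. Lemma \ref{mom}(b) with $p=2$, together with \eqref{T} and \eqref{sumY}, gives
\[
\|\Gamma-\E\Gamma\|_2\le C\lambda\sum_{\ell\le m}\sum_n\sqrt{mn}\,\|Y^{\ell,m}\|_4\,\sqrt m\,n\,\|F^n\|_4\le C\lambda .
\]
This proves \eqref{stein}.
\end{proof}

Part (iii) of Theorem \ref{main} follows from Theorem \ref{BE} and \eqref{tel}. Now let $F$ be any linear combination of the variables $u(t_i,0)-\E[u(t_i,0)]$. If its limiting variance is positive, Theorem \ref{BE} applies. Otherwise $R^{-1/2}S_R\to0$ in $L^2(\Omega)$ by \eqref{lim}. The Cram\'er--Wold device gives the convergence of finite-dimensional distributions in part (ii).

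\section{Proof of tightness}\label{sectight}

Fix $s,t\le T$ and $p>16/\alpha$. Let $G^r$ be the centered difference between the $r$th terms of \eqref{tel} at times $t$ and $s$. By \eqref{loc},
\[
\|G^r\|_p\le C\min\big(r|t-s|^{\alpha/8},\,r^{-3}\big)\le Cr^{-1}|t-s|^{\alpha/16}.
\]
Since $G^r$ is $\A_{4r}$-measurable, Lemma \ref{mom}(b) gives
\[
R^{-1/2}\|A_t(R)-A_s(R)\|_p\le C\sum_r\sqrt r\,\|G^r\|_p\le C|t-s|^{\alpha/16}.
\]
As $A_0(R)=0$, Kolmogorov's criterion gives tightness. This completes the proof of Theorem \ref{main}(ii). \qed

\section{Proof of Theorem \ref{global} and Proposition \ref{resp}}\label{secglobal}

Fix $T$. The nonlinearity in \eqref{cut} is bounded and globally Lipschitz, because $\chi_r$ has compact support. So \eqref{cut} defines a flow $\Phi^\e_{s,t}$ on $C_b(\R^d)$. Its solutions are classical and satisfy the comparison principle. Put $u_\e^r(t)=\Phi^\e_{0,t}1$. This field depends only on the noise in $\R\times B_{r+2}$, and it solves \eqref{app} in $B_r$.

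Cover a neighborhood of $[0,T]\times B_{r+1}$ by $O(r^d)$ boxes of fixed size, as required in {\bf (R2)}. Let $M_r^\e$ be $2$ plus the largest norm of $Z^\e$ on these boxes; we may take it increasing in $r$. Let $\delta_r(\e,\e')$ be the largest distance between $Z^\e$ and $Z^{\e'}$ on them. By {\bf (M)} and stationarity, $\delta_r(\e,\e')\to0$ in probability as $\e,\e'\to0$.

We write $\Theta_r$ for $C(M_r^\e)^{q'}$, where $C$ and $q'$ are deterministic, do not depend on $r$ or $\e$, and may increase from line to line. Bounding a maximum by a sum gives
\begin{equation}\label{Theta}
\sup_{\e\le1}\E[\Theta_r^p]\le C_p\,r^d\qquad\text{for every }p\ge1 .
\end{equation}

The following lemma is the only place where {\bf (R2)} and {\bf (R3)} are used.

\begin{lemma}\label{local}
There is a constant $C\ge1$ with the following property. Let $M\ge M_r^\e$, $K\ge1$ and $\Lambda=CMK^q$. Let $c\in\R$ and $f,g\in C_b(\R^d)$, with $\|f-c\|_\infty\le K$ and $\|g-c\|_\infty\le K$. If $0\le s\le t\le T$ and $\Lambda(t-s)^\kappa\le1$, then
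\begin{align}
\|\Phi^\e_{s,t}f-P_{t-s}f\|_\infty&\le\Lambda(t-s)^\kappa,\label{La}\\
\|\Phi^\e_{s,t}f-\Phi^\e_{s,t}g-P_{t-s}(f-g)\|_\infty&\le\Lambda(t-s)^\kappa\|f-g\|_\infty .\label{Lb}
\end{align}
If also $M\ge M_r^{\e'}$, then
\begin{equation}\label{Lc}
\|\Phi^\e_{s,t}f-\Phi^{\e'}_{s,t}f\|_\infty\le\Lambda\,\delta_r(\e,\e').
\end{equation}
\end{lemma}

\begin{proof}
Let $D$ multiply each tree with $i$ noises by $M^{-i}$, and replace $Z^\e=(\Pi,\Gamma)$ by $(\Pi D,D^{-1}\Gamma D)$. This is an admissible model for $\dot W_\e/M$. Its norms on our boxes are bounded by a constant, since each random component is divided by a positive power of $M$. Distances between models do not increase.

Use this model and the unknown $(v-c)/K$. The coefficients become
\[
F(y)=M\sigma(c+Ky)/K,\qquad B(y)=b(c+Ky)/K .
\]
Their $C^q$ norms are at most $CMK^{q-1}$, uniformly in $c$. The lift $V_f$ of $P_{\cdot-s}(f-c)/K$ has norm at most a constant $C_0$. If the constant in $\Lambda$ is large, {\bf (R2)} shows that $V\mapsto V_f+\mathcal N(V)$ is a $\frac12$-contraction of the ball of radius $C_0+1$ in $\mathcal D$. Let $V$ be its fixed point. Undoing the two rescalings, {\bf (R3)} and uniqueness for \eqref{cut} give $c+K\langle V,\1\rangle=\Phi^\e_{s,\cdot}f$.

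Now \eqref{La} follows from $V-V_f=\mathcal N(V)$ and {\bf (R2)}. If $V'$ is the fixed point for $g$, then $\|V-V'\|\le2C_0\|f-g\|_\infty/K$, and \eqref{Lb} follows from
\[
V-V'-(V_f-V_g)=\mathcal N(V)-\mathcal N(V').
\]
For two models, {\bf (R2)} bounds the distance between the fixed points by half of itself plus $\delta_r(\e,\e')$. This gives \eqref{Lc}.
\end{proof}

\begin{lemma}\label{apriori}
For $s,t\le T$ we have $\|u_\e^r(t)\|_\infty\le K_r:=C(M_r^\e)^{1/\kappa}$, and
\begin{equation}\label{hol}
|u_\e^r(t,x)-u_\e^r(s,y)|\le\Theta_r\big(|t-s|^{1/2}+|x-y|\big)^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{La} with $K=1$ and $f=c$. It gives $|\Phi^\e_{s,t}c-c|\le1$ for every constant $c$, as long as $t-s\le\tau_0=(CM_r^\e)^{-1/\kappa}$. Compare $u_\e^r$ with the solutions started at time $s$ from the constants $\pm\|u_\e^r(s)\|_\infty$. The supremum norm grows by at most $1$ in each time step $\tau_0$, which proves the first bound.

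Next apply \eqref{La} with $K=K_r$ and $c=0$, and use the trivial bound $2K_r$ when $\Lambda(t-s)^\kappa>1$. For all $s\le t\le T$ this gives
\[
\|u_\e^r(t)-P_{t-s}u_\e^r(s)\|_\infty\le\Theta_r(t-s)^\kappa .
\]
Let $s\le t$ and $\rho=|t-s|^{1/2}+|x-y|$. We may assume $\rho\le1$. Put $s_0=(s-\rho)^+$. At both points, $u_\e^r$ is within $\Theta_r\rho^\kappa$ of the heat flow started from $u_\e^r(s_0)$. That flow is constant if $s_0=0$. Otherwise its values at the two points differ by at most $CK_r\rho^{1/2}$. This proves \eqref{hol}.
\end{proof}

\begin{lemma}\label{barrier}
Let $K\ge K_r$. Let $v$ be continuous on $[0,T]\times B_r$ and solve \eqref{app} classically in its interior, with $v(0)=1$ and $|v|\le K$. Then on $[0,T]\times B_r$,
\[
|v-u_\e^r|(t,x)\le\exp\big(C(M_r^\e K^q)^{1/\kappa}\big)\,2^{|x|-r}.
\]
\end{lemma}

\begin{proof}
Put $w=|v-u_\e^r|\le2K$, $\zeta(y)=|y|^2\wedge1$ and $\eta=1/64$. Take $\Lambda$ from Lemma \ref{local} with $7K$ in place of $K$. Choose $\tau$ of order $\Lambda^{-1/\kappa}$, dividing $T$, such that $\Lambda\tau^\kappa\le\eta$ and $\|P_\theta\zeta-\zeta\|_\infty\le\eta$ for $\theta\le\tau$.

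Fix $|x|\le r-1$ and a time interval $J=[s,s+\tau]$. Let $w_0$ be the supremum of $w$ over $\{s\}\times(x+B_1)$, and let $w_1\ge w_0$ be its supremum over $J\times(x+B_1)$. We claim that
\begin{equation}\label{step}
\sup_{t\in J}w(t,x)\le w_0+w_1/8 .
\end{equation}
Define
\[
g=w_0+4\eta w_1+w_1\zeta(\cdot-x),\qquad\bar u(t)=\Phi^\e_{s,t}\big(u_\e^r(s)+g\big).
\]
Then $\|g\|_\infty\le3w_1\le6K$. By \eqref{Lb} and the choice of $\tau$,
\[
|\bar u-u_\e^r-g|\le4\eta w_1\qquad\text{on }J\times\R^d .
\]
Hence $\bar u\ge u_\e^r+w_0+w_1\zeta(\cdot-x)\ge v$ on the parabolic boundary of $J\times(x+B_1)$. In this cylinder $\bar u$ and $v$ solve the same equation, so $v\le\bar u$ there. At the point $x$ this gives $v-u_\e^r\le w_0+8\eta w_1$. The same argument with $-g$ proves \eqref{step}.

Let $N_j$ be the supremum of $2^{r-|x|}w(t,x)$ over $[(j-1)\tau,j\tau]\times B_r$, and let $N_0=0$. Use \eqref{step} for $|x|\le r-1$ and $w\le2K$ elsewhere. This gives
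\[
N_j\le\max\big(4K,\ 2N_{j-1}+N_j/4\big).
\]
Hence $N_j\le4K\,3^j$, and the lemma follows since $j\le T/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Apply Lemma \ref{barrier} to $v=u_\e^{2r}$ and $K=K_{2r}$. It gives
\begin{equation}\label{dyad}
\sup_{t\le T,\,|x|\le r/2}|u_\e^{2r}-u_\e^r|\le\min\big(\Theta_{2r},\,e^{\Theta_{2r}}2^{-r/2}\big).
\end{equation}
The right-hand side is at most $e^{-r/5}$ when $\Theta_{2r}\le r/10$. By \eqref{Theta}, the complementary event has probability $O(r^{-N})$ for every $N$. So the $L^p$ norm of \eqref{dyad} is $O(r^{-N})$ for all $p$ and $N$, uniformly in $\e$.

It follows that, as $r\to\infty$, $u_\e^r$ converges locally uniformly to a field $u_\e$, almost surely and in $L^p$. The first bound in \eqref{loc} holds for $u_\e-u_\e^r$, uniformly in $\e$. For fixed $\e$ and every $\eta>0$, the Borel--Cantelli lemma shows that almost surely $M_r^\e=O(r^\eta)$ and $\sup_{t\le T}|\dot W_\e(t,x)|=O((1+|x|)^\eta)$. By dominated convergence, $u_\e$ is a mild solution of \eqref{app}. Conversely, any continuous mild solution is classical, and it is $O((1+|x|)^\eta)$ because the coefficients are bounded. By Lemma \ref{barrier} it equals $\lim_ru_\e^r$. This proves uniqueness. In particular, $u_\e$ commutes with spatial translations of the noise.

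Now fix $r$. Take $M=\max(M_r^\e,M_r^{\e'})$ and $K=CM^{1/\kappa}$ in Lemma \ref{local}. Iterating \eqref{Lb} and \eqref{Lc} over steps of length $\Lambda^{-1/\kappa}$ gives
\[
\sup_{t\le T}\|u_\e^r(t)-u_{\e'}^r(t)\|_\infty\le2^{1+T\Lambda^{1/\kappa}}\Lambda\,\delta_r(\e,\e').
\]
The right-hand side tends to $0$ in probability, also when two different mollifiers are used. By Lemma \ref{apriori} and \eqref{Theta}, $u_\e^r$ therefore converges uniformly, in every $L^p$, to a field $u^r$. Since $u_\e^r\to u_\e$ uniformly in $\e$, the fields $u_\e$ converge as well, and the first bound in \eqref{loc} passes to the limit. The second follows from \eqref{hol} and \eqref{Theta}, as $\kappa/2=\alpha/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resp}]
(a) Take $T=t$, and choose $r\in\LL$ of order $\tau^{-\kappa/8}$. The shifts $h$ have bounded Cameron--Martin norm, so
\begin{equation}\label{CM}
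\|X^h\|_p\le C_p\|X\|_{2p}\qquad\text{for every functional }X .
\end{equation}
Let $|x|>r/2$. By \eqref{loc} and stationarity, $u(t,x)$ is within $C|x|^{-N}$ in $L^2$ of a functional of the noise within distance $|x|/2$ of $x$. For small $\tau$, the shift does not affect that functional. By \eqref{CM}, the region $|x|>r/2$ contributes $o(\tau^2)$. On $|x|\le r/2$ we may likewise replace $u$ by $u^r$. We may then replace $u^r$ by $u_\e^r$, letting $\e\to0$ before $\tau\to0$.

For small $\e$, the field $v=(u_\e^r)^h$ equals $u_\e^r$ up to time $t-\tau$. Afterwards it solves \eqref{cut} with the additional forcing $f=\sigma(v)h_\e$, where $h_\e$ is the mollification of $h$. Take $\Lambda$ from Lemma \ref{local} with $K=3K_r$. By \eqref{Theta}, the event $\{\Lambda\tau^\kappa>1\}$ has probability $O(\tau^N)$ for every $N$. By Lemma \ref{apriori} and \eqref{CM} it contributes $o(\tau^2)$. We work on its complement.

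Suppose $\|v\|_\infty\le2K_r$ up to a time $t'\in(t-\tau,t]$. Take a uniform partition $(s_i)$ of $[t-\tau,t']$ with mesh $\theta$. For fixed $\e$ and fixed noise, Gronwall's lemma gives
\[
v(s_{i+1})-\Phi^\e_{s_i,s_{i+1}}v(s_i)=\int_{s_i}^{s_{i+1}}P_{s_{i+1}-s}f(s)\,ds+O(\theta^2).
\]
Apply \eqref{Lb} to each term of the telescoping sum
\[
v(t')-u_\e^r(t')=\sum_i\Big(\Phi^\e_{s_{i+1},t'}v(s_{i+1})-\Phi^\e_{s_{i+1},t'}\Phi^\e_{s_i,s_{i+1}}v(s_i)\Big),
\]
and let $\theta\to0$. Since $\|f\|_\infty\le C\tau$, we obtain
\begin{equation}\label{duh}
\Big\|v(t')-u_\e^r(t')-\int_{t-\tau}^{t'}P_{t'-s}f(s)\,ds\Big\|_\infty\le C\Lambda\tau^{2+\kappa}.
\end{equation}
In particular $\|v(t')-u_\e^r(t')\|_\infty\le C\tau^2$. For small $\tau$, continuity in time shows that $\|v\|_\infty$ never reaches $2K_r$. So \eqref{duh} holds up to $t'=t$.

By the last bound and \eqref{hol}, at $t'=t$ the integral in \eqref{duh} differs from $\tau^2\phi\,\sigma(u_\e^r(t))$ by at most $\Theta_r\tau^{2+\kappa/2}+C\sup|h_\e-h|$. Take expectations, integrate over $|x|\le r/2$, and let $\e\to0$. By \eqref{Theta} the total is $O(r^2\tau^{2+\kappa/2})=o(\tau^2)$.

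\smallskip
(b) Every $\sigma_\ft$ has a factor $\sigma$, so the constant $z$ solves \eqref{cut}. Suppose $z<1$; the other case is symmetric. Take $\Lambda$ from Lemma \ref{local} with $K=1+|z|$, and take $\tau$ with $\Lambda\tau^\kappa=1/2$. For $0<\beta\le1-z$ and $s'-s\le\tau$, \eqref{Lb} gives $\Phi^\e_{s,s'}(z+\beta)\ge z+\beta/2$. By comparison and iteration,
\[
u_\e^r(t,0)\ge z+(1-z)e^{-\Theta_r}.
\]
Fix a large $r$. By \eqref{Theta}, for every $\e$ the event that $\Theta_{2n}\le n/10$ for all $n\ge r$ has probability at least $1/2$. On this event, \eqref{dyad} gives
\[
u_\e(t,0)-z\ge(1-z)e^{-r/10}-2e^{-r/5}>0 .
\]
This lower bound does not depend on $\e$. Hence $u_\e(t,0)$ does not converge to $z$ in probability.
\end{proof}

\end{document}
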